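\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathbf{m}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Free group actions without matchings]{The measurable Hall theorem fails for free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Schreier graphing of a generic pmp action of the free group $\F_k$, $k\ge2$, has no measurable perfect matching, answering a question of Kun. This holds for exactly those generating sets whose Cayley graph is bipartite. The negative part follows from a description of all integrable circulations in a generic action of an arbitrary finitely generated group. Kun's treeing without circulations is a special case.

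For the positive part we prove that a non-bipartite Cayley graph of a group that is not virtually cyclic has a measurable perfect matching in every free pmp action. We also construct a one-ended bipartite graphing that has a positive fractional perfect matching but no measurable perfect matching.
\end{abstract}

\maketitle

\section{Introduction}

{\bf Hall's theorem} implies that every regular bipartite graph has a perfect matching. For {\it graphings}, that is, locally finite probability measure preserving (pmp) Borel graphs, one asks for a measurable matching that covers almost every vertex. Laczkovich \cite{Lac} showed that this can fail in degree two.

There are {\bf positive results} under extra assumptions. Lyons and Nazarov \cite{LN} found measurable perfect matchings in the Bernoulli actions of non-amenable groups with bipartite Cayley graphs, and Cs\'oka and Lippner \cite{CL} removed the bipartiteness assumption. Both proofs use expansion. Bowen, Kun and Sabok \cite{BKS} treated one-ended hyperfinite bipartite graphings. See Bernshteyn, Bowen and Weilacher \cite{BBW} for unbalanced graphs.

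The main {\bf negative result} is due to Kun \cite{Kun}. For every $d\ge 2$ he built a $d$-regular, measurably bipartite, acyclic graphing (a {\it treeing}) that has no non-zero integrable circulation, and therefore no measurable perfect matching. Kun and T\'oth \cite{KT} refined the construction. They obtained, among other examples, a free action of $\F_k$ whose only $L^2$ circulations come from the generators. Kun asked the following \cite[Section 5]{Kun}.

\begin{question}\label{q:kun}
For which finitely generated groups does the Schreier graphing of every free ergodic pmp action, with respect to every finite symmetric generating set, have a measurable perfect matching? In particular, does this fail for the free group with its standard generators?
\end{question}

No non-amenable group without this property was known in \cite{Kun}. As Kun points out, circulations obstruct matchings only in measurably bipartite graphings, whereas a measurably bipartite Schreier graphing of $\F_k$ always has a measurable perfect matching. We settle the case of free groups for every generating set. {\it Generic} means comeager in the weak topology. A generic action of $\F_k$ is free and weakly mixing.

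\begin{theorem}\label{free}
Let $k\ge2$ and let $S$ be a finite symmetric generating set of $\F_k$.
\begin{enumerate}
\item If the Cayley graph is bipartite, then the Schreier graphing of a generic pmp action has no measurable perfect matching.
\item Otherwise the Schreier graphing of every free pmp action has one.
\end{enumerate}
\end{theorem}

Part (1) comes from an extension of Kun's theorem to all finitely generated groups. A {\it $\Gamma$-graph} is a connected locally finite graph $G$ on which $\Gamma$ acts with finite vertex stabilizers and finitely many vertex orbits. Cayley graphs are examples. A free pmp action of $\Gamma$ on $X$ gives a graphing $G_X$ whose components are copies of $G$. It carries two obvious kinds of circulations: the {\it constant} ones, which come from $\Gamma$-invariant circulations on $G$, and the {\it cycle flows}, which run around finite cycles. Generically there is nothing else. We allow the circulations to be twisted by a sign character $\chi$, and this removes the need for a measurable bipartition. Precise definitions are in Section~\ref{s:def}.

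\begin{theorem}\label{main}
Let $G$ be a $\Gamma$-graph and $\chi:\Gamma\to\{\pm1\}$ a homomorphism. For a generic pmp action of $\Gamma$, every integrable $\chi$-circulation is the sum of a constant $\chi$-circulation and an $L^1$-limit of finite sums of cycle flows.
\end{theorem}

We keep the strategy of \cite{Kun}, which is to destroy a circulation by creating a potential whose gradient correlates with it. There, and in \cite{KT}, the potential is a coordinate of a truncated abelian cover of a finite graph, and the boundary is repaired by surgery. We instead take an extension of $X\times X$ by a circle and fold it by an involution. The result is again an action of $\Gamma$, so no surgery is needed. The closest result on cocycles that we know is due to Goldbring, Seward and Tucker-Drob \cite{GST}: in existentially closed actions, cocycles into finite groups are coboundaries.

{\bf Treeings.} For trees the description is especially simple.

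\begin{cor}\label{trees}
Let the $\Gamma$-graph $G$ be a tree. For a generic pmp action, all integrable circulations and all measurable fractional perfect matchings of $G_X$ are constant. In particular, $G_X$ has a measurable perfect matching if and only if $G$ has a $\Gamma$-invariant one.
\end{cor}

The group $\Z/d\Z*\Z/d\Z$ acts on the $d$-regular tree, preserving the bipartition, with one orbit of edges. The only constant circulation is zero, and we recover Kun's theorem. The groups $\Z/d\Z*\Z$, $\F_d$ and $(\Z/2\Z)^{*d}$ give Theorems 1.2, 1.3 and 1.4 of \cite{KT}, the first two with $L^1$ in place of $L^2$. For $\F_k$ with its standard generators, the only measurable regular spanning subgraphs are the unions of generator classes. Hence the measurable edge chromatic number is $2k+1$, the largest value allowed by \cite{GP}.

The exponent $1$ cannot be lowered.

\begin{prop}\label{sharp}
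Every $d$-regular treeing with $d\ge3$ has a measurable integer-valued function on its edges that sums to $1$ at a.e.\ vertex and lies in $L^p$ for all $0<p<1$. So if the treeing is measurably bipartite, it has a nowhere zero circulation in all these spaces.
\end{prop}

{\bf Other groups.} Both parts of Theorem~\ref{free} hold in greater generality.

\begin{theorem}\label{hnn}
Let $\Gamma$ be a finitely generated HNN extension of a group $\Lambda$ over a finite subgroup of odd order. Let $\chi:\Gamma\to\{\pm1\}$ be trivial on $\Lambda$ and equal to $-1$ on the stable letter. For every finite symmetric generating set $S\subseteq\chi^{-1}(-1)$, the Schreier graphing of a generic pmp action has no measurable perfect matching.
\end{theorem}

Such an $S$ always exists. Thus the property in Question~\ref{q:kun} fails for $\Lambda*\Z$ whenever $\Lambda$ is finitely generated. The two-ended case of this obstruction appears in \cite{BKS}.

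\begin{theorem}\label{nonbip}
Let $\Gamma$ be a group that is not virtually cyclic, and $S$ a finite symmetric generating set with non-bipartite Cayley graph. Then the Schreier graphing of every free pmp action of $\Gamma$ has a measurable perfect matching.
\end{theorem}

So the property holds for every infinite finitely generated group without a subgroup of index two. In the non-bipartite case Theorem~\ref{nonbip} extends \cite{CL} from Bernoulli actions to all free actions, and to amenable groups. A Baire measurable analogue for non-amenable groups is due to Kastner and Lyons \cite{KL}. Combined with the bipartite case \cite{LN,BKS}, the theorem gives a factor of iid perfect matching on every Cayley graph of a group that is not virtually cyclic. This answers the question on one-ended Cayley graphs in \cite[Section 1.1]{BKS}.

{\bf One-ended graphings.} By \cite[Theorem 1.1]{BKS}, a hyperfinite one-ended bipartite graphing with an everywhere positive measurable fractional perfect matching has a measurable perfect matching. Hyperfiniteness cannot be dropped.

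\begin{theorem}\label{oneend}
There is a one-ended, measurably bipartite graphing of maximum degree three that has an everywhere positive measurable fractional perfect matching, but no measurable perfect matching.
\end{theorem}

We do not answer Question~\ref{q:kun} for all groups. For groups that are not virtually cyclic, what remains concerns only bipartite Cayley graphs.

{\sc Organization of the paper.} Section~\ref{s:def} fixes the notation. Sections~\ref{s:fold} and~\ref{s:weight} develop the tools for the negative and the positive results, respectively. The theorems are proved in Section~\ref{s:proofs}, and Section~\ref{s:further} contains open problems.

\section{Definitions, notation}\label{s:def}

Groups are countably infinite, generating sets do not contain the identity, and null sets are ignored. A {\it fractional perfect matching} is a non-negative function on the edges that sums to $1$ at every vertex. For a set $A$ of vertices, $\partial A$ is the set of edges with exactly one end in $A$. In a graphing of bounded degree, every measurable set has a measurable subset that is maximal subject to having pairwise distances greater than a given $r$ \cite{KST}.

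Fix a standard atomless probability space $(X,\mu)$. The pmp actions of $\Gamma$ on $X$ form a Polish space in the {\it weak topology}: $\alpha_n\to\alpha$ if $\mu(\alpha_n(\gamma)A\,\triangle\,\alpha(\gamma)A)\to0$ for all $\gamma\in\Gamma$ and all measurable $A$. A generic action is free \cite[Section 10]{Kec}. It is weakly mixing if $\Gamma$ does not have Property (T) \cite{KP}, which covers the groups in Corollary~\ref{trees} and Theorem~\ref{hnn}.

Let $G=(V,E)$ be a $\Gamma$-graph, $V_0$ a set of orbit representatives for $V$, and $D$ the finite set of oriented edges starting in $V_0$. The graphing $G_X$ is the quotient of $X\times G$ by the diagonal action. The copy of $X/\Gamma_v$ over $v\in V_0$ has weight proportional to $1/|\Gamma_v|$. For the Cayley graph, whose edges are the pairs $\{\gamma,\gamma s\}$, this is the Schreier graphing. We view a function on $G_X$ as an equivariant family, indexed by $x\in X$, of functions on $G$. It is {\it constant} if it does not depend on $x$.

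Fix a homomorphism $\chi:\Gamma\to\{\pm1\}$. A {\it $\chi$-potential} is a measurable family of functions $f_x:V\to\R$, and a {\it $\chi$-flow} is a measurable family of antisymmetric functions $\varphi_x$ on the oriented edges, such that
\[ f_{\gamma x}(\gamma v)=\chi(\gamma)f_x(v),\qquad \varphi_{\gamma x}(\gamma e)=\chi(\gamma)\varphi_x(e).\]
For $\chi=1$ these are the usual potentials and flows on $G_X$. We drop $\chi$ from the names when it is fixed. A flow $\varphi$ is {\it integrable} if $x\mapsto\varphi_x(e)$ is integrable for every $e$. Its {\it mean} $\bar\varphi(e)=\int\varphi_x(e)\,d\mu$ is then a constant flow. A flow is a {\it circulation} if $\sum_u\varphi_x(v,u)=0$ for every $v$. It is {\it closed} if its sum around every oriented cycle of $G$ is zero.

For $\beta\in L^1(X)^D$ and a bounded flow $c$ put
\[\langle\beta,c\rangle=\sum_{(v,u)\in D}\frac1{|\Gamma_v|}\int\beta_x(v,u)\,c_x(v,u)\,d\mu(x).\]
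We identify an integrable flow with its restriction to $D$. Under this pairing the bounded flows form the dual of the space of integrable flows. Write $\nabla f(u,v)=f(v)-f(u)$. The mass transport principle gives
\begin{equation}\label{orth}
\langle\varphi,\nabla f\rangle=0
\end{equation}
for every integrable circulation $\varphi$ and bounded potential $f$. This is the observation of Lov\'asz \cite{Lov} used in \cite{Kun}.

Let $C$ be an oriented cycle of $G$, with antisymmetric indicator $1_C$, and let $\xi\in L^1(X)$. The associated {\it cycle flow} is
\[\varphi_x=\sum_{\gamma\in\Gamma}\chi(\gamma)\,\xi(\gamma^{-1}x)\,1_{\gamma C}.\]
A change of variables gives $\langle\varphi,c\rangle=2\int\xi(x)\sum_{e\in C}c_x(e)\,d\mu$. Hence a bounded flow annihilates all cycle flows if and only if it is closed.

\section{Folding}\label{s:fold}

Fix $G$, $\chi$ and a vertex $o$. The first lemma turns a closed flow into a gradient, at the price of a small change in the action.

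\begin{lemma}\label{fold}
Let $\Gamma$ act on $(X,\mu)$ and let $c$ be a closed flow with $|c|\le1$. For every positive integer $N$ there are a pmp action on a standard atomless space $(Y_N,\nu_N)$, a measure preserving map $\pi_N:Y_N\to X$, and a bounded potential $f^N$ over $Y_N$ with $|\nabla f^N|\le2$, such that as $N\to\infty$:
\begin{enumerate}
\item $\nu_N\{y:\pi_N(\gamma y)\ne\gamma\pi_N(y)\}\to0$ for every $\gamma\in\Gamma$;
\item $\langle\beta\circ\pi_N,\nabla f^N\rangle\to\langle\beta,c-\bar c\rangle$ for every bounded $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the set of triples $(x,x',h)$ with $x,x'\in X$ and
\[h:V\to\R/4N\Z,\qquad\nabla h\equiv c_x-c_{x'}\pmod{4N}.\]
Since $c$ is closed and $G$ is connected, $h$ is determined by $x$, $x'$ and the value $h(o)$, which is arbitrary. Choose $x$, $x'$ and $h(o)$ independently, the last one uniformly. Then every $h(v)$ is uniform and independent of $(x,x')$. Therefore
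\[\gamma(x,x',h)=(\gamma x,\gamma x',\chi(\gamma)\,h\circ\gamma^{-1})\]
defines a pmp action on $Z$, and
\[J(x,x',h)=(x',x,2N-h)\]
is a measure preserving involution of $Z$. They commute, because $2N\equiv-2N$. Let $Y_N=Z/J$ with the quotient action.

Almost every $J$-orbit has a unique {\it representative} with $h(o)=t\in(-N,N)$. For this representative, $x$, $x'$ and $t$ are independent, $x$ and $x'$ have law $\mu$, and $t$ is uniform. Put $\pi_N(y)=x$.

Define $\omega:\R/4N\Z\to[-N,N]$ by $\omega(t)=t$ on $[-N,N]$ and $\omega(t)=2N-t$ on $[N,3N]$. This function is odd and $1$-Lipschitz, and $\omega(2N-t)=\omega(t)$. So $f^N_y=\omega\circ h$ is well defined on $Y_N$, it is a potential, and $|\nabla f^N|\le2$.

Fix $r$. With probability at least $1-2r/N$ the representative has $|t|<N-2r$. In that case $h$ takes values in $(-N,N)$ on the ball of radius $r$ around $o$, and $\nabla f^N_y=c_x-c_{x'}$ on this ball. This gives (2), as $x'$ is independent of $x$. If the ball contains $\gamma^{-1}o$, then $\gamma(x,x',h)$ is again a representative. This gives (1).
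\end{proof}

For an action $\alpha$ on $X$ and $\beta\in L^1(X)^D$ define
\[\Phi(\alpha,\beta)=\sup\{\langle\beta,\nabla f\rangle: f\text{ is a bounded potential for }\alpha,\ |\nabla f|\le2\}.\]
This is Lipschitz in $\beta$, uniformly in $\alpha$.

\begin{lemma}\label{lsc}
For every $\beta$, the function $\Phi(\cdot,\beta)$ is lower semicontinuous.
\end{lemma}

\begin{proof}
Let $f$ be a potential for $\alpha$ with $|f|\le K$ and $|\nabla f|\le2$. We transfer it to another action $\alpha'$ by McShane's Lipschitz extension formula. For $\gamma\in\Gamma$ and $v\in V_0$ put $g_x(\gamma,v)=\chi(\gamma)f_{\alpha'(\gamma^{-1})x}(v)$, and let
\begin{align*}
f^-_x(u)&=\inf_{\gamma,v}\big(g_x(\gamma,v)+2\dist(u,\gamma v)\big),\\
f^+_x(u)&=\sup_{\gamma,v}\big(g_x(\gamma,v)-2\dist(u,\gamma v)\big).
\end{align*}
Both functions are $2$-Lipschitz in $u$ and bounded by $K$. For the action $\alpha'$ we have $f^\pm_{\gamma x}(\gamma u)=f^\pm_x(u)$ if $\chi(\gamma)=1$, and $f^\pm_{\gamma x}(\gamma u)=-f^\mp_x(u)$ if $\chi(\gamma)=-1$. So $f'=(f^++f^-)/2$ is a bounded potential for $\alpha'$ with $|\nabla f'|\le2$.

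If $\alpha'=\alpha$, then $g_x(\gamma,v)=f_x(\gamma v)$, and hence $f'=f$. Only the finitely many pairs with $\dist(u,\gamma v)\le K$ matter in the two formulas, and each $g(\gamma,v)$ depends continuously in measure on $\alpha'$. Thus $\nabla f'(e)\to\nabla f(e)$ in measure as $\alpha'\to\alpha$. By dominated convergence, $\langle\beta,\nabla f'\rangle\to\langle\beta,\nabla f\rangle$.
\end{proof}

\begin{lemma}\label{generic}
For a generic action $\alpha$, the inequality $\langle\beta,c-\bar c\rangle\le\Phi(\alpha,\beta)$ holds for every $\beta\in L^1(X)^D$ and every closed flow $c$ with $|c|\le1$.
\end{lemma}

\begin{proof}
A lower semicontinuous function on a Polish space is continuous at a comeager set of points. Fix a countable dense set of finite-valued $\beta$, and let $\alpha$ be a point of continuity of $\Phi(\cdot,\beta)$ for all of them. It suffices to prove the inequality for these $\beta$.

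Apply Lemma~\ref{fold} to $\alpha$ and $c$. Take a refining sequence of finite partitions $\mathcal P_N$ that generates the $\sigma$-algebra of $X$, with $\beta$ constant on the parts. Choose isomorphisms $\theta_N:Y_N\to X$ such that $\theta_N^{-1}A=\pi_N^{-1}A$ for all $A\in\mathcal P_N$. Let $\alpha_N$ be the action on $Y_N$, transferred to $X$ by $\theta_N$.

If $A$ and $B$ are unions of parts of some $\mathcal P_n$, then for $N\ge n$ property (1) gives
\[\mu(\alpha_N(\gamma)A\,\triangle\,B)=\nu_N(\gamma\pi_N^{-1}A\,\triangle\,\pi_N^{-1}B)\longrightarrow\mu(\alpha(\gamma)A\,\triangle\,B).\]
Such sets are dense in the measure algebra, so $\alpha_N\to\alpha$. Since $\beta\circ\theta_N=\beta\circ\pi_N$, property (2) gives
\[\Phi(\alpha,\beta)=\lim\Phi(\alpha_N,\beta)\ge\lim\langle\beta\circ\pi_N,\nabla f^N\rangle=\langle\beta,c-\bar c\rangle.\qedhere\]
\end{proof}

\section{Weighted matchings}\label{s:weight}

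In this section $G=(V,E)$ is a Cayley graph of $\Gamma$, and the action on $X$ is free. For an invariant random function $y$ on $E$, in particular for a measurable function on the edges of $G_X$, write $\m(y)=\mathbb E\sum_{e\ni1}y(e)$. For a set $M$ of edges, $\m(M)$ means $\m(1_M)$. If $M$ is a matching, this is the measure of the set of covered vertices.

Call a fractional perfect matching $\psi$ {\it admissible} if $\psi(\partial A)\ge1$ for every finite set $A$ of odd size. These are the inequalities of Edmonds' perfect matching polytope. We need the following measurable version of his theorem.

\begin{lemma}\label{edmonds}
Let $\psi$ be a measurable admissible fractional perfect matching of $G_X$, and let $w$ be a measurable function on the edges with values in $\{0,\dots,W\}$. Then the supremum of $\m(w1_M)$ over measurable matchings $M$ is at least $\m(w\psi)$.
\end{lemma}

When $\Gamma$ is not amenable we cannot cut the graphing into finite pieces, so we need a dual solution that is defined canonically. The next lemma provides one. It is a variant of known descriptions of canonical matching duals, see Seb\H{o} \cite{Seb} and Cygan, Gabow and Sankowski \cite{CGS}.

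For a finite graph $H$ with non-negative integer weights $w$, let $\nu(H)$ be the maximum weight of a matching. Put
\[q_H(v)=\nu(H)-\nu(H-v),\qquad g(uv)=w(uv)-q_H(u)-q_H(v).\]
For an integer $\tau$, let $H_\tau$ be the spanning subgraph formed by the edges with $g\ge\tau$. Given a matching $M$, call a vertex {\it $\tau$-exposed} if it is not covered by $M\cap H_\tau$.

\begin{lemma}\label{finite}
Let $M$ be a matching of maximum weight in $H$. If two distinct $\tau$-exposed vertices lie in the same component of $H_\tau$, then $\tau\le0$ and neither of them is covered by $M$.
\end{lemma}

\begin{proof}
Form $H'$ by adding a clique $Q$ on $|V(H)|+1$ vertices, joined to every vertex of $H$. Give the new edges weight zero, set $q_H=0$ on $Q$, and extend $g$ by the same formula. Call a matching of $H'$ {\it near-perfect} if it misses exactly one vertex. For every $v\in V(H')$, the largest $g$-weight of a near-perfect matching missing $v$ is $\nu(H)-\sum_uq_H(u)$, which does not depend on $v$. The matching $M$ extends to a near-perfect matching $M'$ of this weight that misses some $r\in Q$.

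Choose an integer $L>-\tau$ so large that $g+L>0$ and all matchings of maximum $(g+L)$-weight are near-perfect. By Edmonds' theorem \cite{Edm}, \cite[Chapter 25]{Sch}, there are numbers $y_v\ge0$, and numbers $z_B>0$ indexed by a laminar family of odd sets, such that
\[y_u+y_v+\sum_{B\ni u,v}z_B\ge g(uv)+L\]
on every edge, and $\sum y_v+\sum z_B(|B|-1)/2$ equals the maximum $(g+L)$-weight. Every vertex is missed by some optimal matching, so complementary slackness gives $y=0$. It also gives equality on the edges of $M'$, and shows that every $B$ in the family contains $(|B|-1)/2$ edges of $M'$.

Consider the maximal sets $B$ in the family with $\sum_{B'\supseteq B}z_{B'}\ge\tau+L$. They are disjoint. Every edge of $H'_\tau$ lies in one of them, and every edge of $M'$ lying in one of them belongs to $H'_\tau$. Hence every component of $H'_\tau$ has at most one vertex that is not covered by $M'\cap H'_\tau$.

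If $\tau>0$, then $H'_\tau$ has no new edges, and we are done. Let $\tau\le0$, and suppose that $u\ne v$ are $\tau$-exposed vertices in one component of $H_\tau$, with $u$ covered by $M$. Then $u$ is not covered by $M'\cap H'_\tau$. So $v$ is covered by it, necessarily by an edge going to $Q$. But $Q$ is connected in $H'_\tau$. Thus $u$ and $r$ are two uncovered vertices in the same component, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{edmonds}]
Choose measurable matchings $M_n$ for which $\m(w1_{M_n})$ tends to the supremum. After passing to a subsequence, the laws of $(w,\psi,M_n)$ converge weakly on the compact space $(\{0,\dots,W\}\times[0,1]\times\{0,1\})^E$. Let $(w,\psi,M)$ have the limit law. This law is invariant, $M$ is a matching, and $\m(w1_M)$ equals the supremum.

Almost surely, no change of finitely many edges of $M$ gives a matching of larger weight. Indeed, being improvable within distance $r$ of the identity is a clopen event. If it had positive probability, then for large $n$ the set of $x$ around which $M_n$ is improvable would have measure bounded away from zero. Improving $M_n$ around a maximal subset with pairwise distances greater than $2r$, as in \cite{EL}, would raise $\m(w1_{M_n})$ by a fixed amount. This is impossible.

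Consider finite sets $U$ with $M\cap\partial U=\emptyset$. The restriction of $M$ to $G[U]$ has maximum weight. Consequently the integer $q_{G[U]}(v)\in[0,W]$ does not increase as $U$ grows, and it equals some $q(v)$ for all large enough $U$. The function $q$ is equivariant, and it vanishes on the vertices missed by $M$. Define $g$, $G_\tau$ and $\tau$-exposed vertices using $q$. The conclusion of Lemma~\ref{finite} holds in $G$, because a counterexample would be witnessed inside some $G[U]$.

Call a $\tau$-exposed vertex {\it special} if $\tau>0$ or if it is covered by $M$. A special vertex is the only $\tau$-exposed vertex in its component $A$ of $G_\tau$. By mass transport, $A$ is almost surely finite. Its other vertices are matched to each other, so $|A|$ is odd and $\psi(\partial A)\ge1$. No edge of $\partial A$ is in $G_\tau$. Let every vertex of $A$ send the $\psi$-weight of its edges outside $G_\tau$ to the special vertex. This gives
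\[\mathbb P(1\text{ is special})\le\m(\psi1_{E\setminus G_\tau}).\]
In other words,
\[\m(M\cap G_\tau)\ge\m(\psi1_{G_\tau})\ \ (\tau>0),\qquad\m(M\setminus G_\tau)\le\m(\psi1_{E\setminus G_\tau})\ \ (\tau\le0).\]
Since $g=\sum_{\tau>0}1_{G_\tau}-\sum_{\tau\le0}1_{E\setminus G_\tau}$, we get $\m(g1_M)\ge\m(g\psi)$. Finally, mass transport shows that $\m((w-g)1_M)$ and $\m((w-g)\psi)$ are both equal to $2\,\mathbb Eq(1)$.
\end{proof}

\section{The proofs}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\alpha$ satisfy Lemma~\ref{generic}, and let $\varphi$ be an integrable circulation. By \eqref{orth} we have $\Phi(\alpha,\varphi)=0$. Applying the lemma to $c$ and $-c$, we obtain
\[\langle\varphi-\bar\varphi,c\rangle=\langle\varphi,c-\bar c\rangle=0\]
for every bounded closed flow $c$. By the Hahn--Banach theorem, $\varphi-\bar\varphi$ lies in the closed span of the cycle flows. The mean $\bar\varphi$ is a constant circulation.
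\end{proof}

Now let $G$ be bipartite, with proper coloring $\sigma:V\to\{\pm1\}$. For a set $A\subseteq V$ with finite boundary, the {\it flux} of a function $\psi$ on the edges is
\[F_A(\psi)=\sum_{uv\in E,\ u\in A,\ v\notin A}\sigma(u)\psi(uv).\]

\begin{lemma}\label{flux}
For a generic action, every measurable fractional perfect matching $\psi$ of $G_X$ satisfies $F_A(\psi_x)=F_A(\bar\psi)$ for a.e.\ $x$, whenever $\partial A$ is finite. Here $\bar\psi=\int\psi_x\,d\mu$.
\end{lemma}

\begin{proof}
Define $\chi$ by $\sigma(\gamma v)=\chi(\gamma)\sigma(v)$. Then
\[\varphi_x(u,v)=\sigma(u)\big(\psi_x(uv)-\bar\psi(uv)\big)\]
is a bounded $\chi$-circulation with mean zero. By Theorem~\ref{main} it is an $L^1$-limit of sums of cycle flows. The total flow out of $A$ defines a continuous linear map from integrable flows to $L^1(X)$. This map vanishes on cycle flows, and hence on $\varphi$.
\end{proof}

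\begin{proof}[Proof of Corollary~\ref{trees}]
A tree has no cycles, so integrable circulations are constant by Theorem~\ref{main}. Every single edge is of the form $\partial A$, so fractional perfect matchings are constant by Lemma~\ref{flux}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hnn}]
The Cayley graph $G$ is properly colored by $\sigma=\chi$. Let $C$ be the subgroup of odd order, and let $T$ be the Bass--Serre tree. Its vertices are the cosets $\gamma\Lambda$, and they are also properly colored by $\chi$. The group acts transitively on the edges of $T$, with stabilizers of order $|C|$. Fix an edge $\varepsilon$ of $T$. Let $A$ be the set of those $\gamma$ for which $\gamma\Lambda$ lies on the side of $\varepsilon$ containing its endpoint of color $+1$.

For $s\in S$ let $v_0=\Lambda,v_1,\dots,v_m=s\Lambda$ be the geodesic in $T$. Its length $m$ is odd, since $\chi(s)=-1$. The edge $\{\gamma,\gamma s\}$ is in $\partial A$ if and only if $\gamma$ maps some edge $v_{i-1}v_i$ to $\varepsilon$. For each $i$ there are exactly $|C|$ such $\gamma$, so $\partial A$ is finite. For such a $\gamma$ we have $\gamma\in A$ if and only if $\gamma v_{i-1}$ has color $+1$, that is, $\chi(\gamma)=(-1)^{i-1}$. As $\chi(\gamma s)=-\chi(\gamma)$, the end of $\{\gamma,\gamma s\}$ that lies in $A$ has color $(-1)^{i-1}$ in either case.

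Let $\psi$ be a measurable fractional perfect matching for a generic action. Its mean gives the edge $\{\gamma,\gamma s\}$ a weight $\psi_s$ independent of $\gamma$, and $\sum_s\psi_s=1$. Each edge corresponds to two pairs $(\gamma,s)$, so
\[F_A(\bar\psi)=\frac12\sum_{s\in S}\psi_s\,|C|\sum_{i=1}^{m(s)}(-1)^{i-1}=\frac{|C|}2.\]
By Lemma~\ref{flux}, $F_A(\psi_x)=|C|/2$ a.e. This is not an integer, so $\psi$ is not a perfect matching.
\end{proof}

We turn to Theorem~\ref{nonbip}. An involution in $S$ gives a perfect matching, so we assume that there is none. Then $d=|S|\ge4$. We need two facts about boundaries. First, $\Gamma$ has at least quadratic growth \cite{Jus}, so by the inequality of Coulhon and Saloff-Coste \cite{CSC} there is $c_0>0$ such that
\begin{equation}\label{iso}
|\partial A|\ge c_0|A|^{1/2}\quad\text{for every finite }A\subseteq\Gamma.
\end{equation}
The second fact goes back to Mader, see also \cite{CL}. We include its proof.

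\begin{lemma}\label{mader}
Every finite set $A$ with $|A|\ge2$ has $|\partial A|\ge d+1$.
\end{lemma}

\begin{proof}
Call a non-empty finite set {\it tight} if its boundary has the least possible size $\kappa\le d$. We show that all tight sets are singletons. Both $|\partial(A\cap B)|+|\partial(A\cup B)|$ and $|\partial(A\setminus B)|+|\partial(B\setminus A)|$ are at most $|\partial A|+|\partial B|$. So if two tight sets intersect and neither contains the other, then their intersection and differences are tight.

Let $A\ni1$ be a smallest tight set with at least two elements. If a translate $B\ne A$ meets $A$, then $A\cap B$ and $A\setminus B$ are singletons. Then $|A|=2$ and $\kappa\ge2d-2>d$, which is absurd. So the translates of $A$ are equal or disjoint, and $A$ is a subgroup. The number $j=|S\setminus A|$ is positive and even, and $|A|\ge\max(2,d-j+1)$. Hence $\kappa=j|A|>d$, a contradiction.
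\end{proof}

The next lemma repairs an almost perfect matching fractionally. We gain room by mixing in the uniform fractional matching, as in \cite{BKS}, and correct the resulting errors along odd cycles.

\begin{lemma}\label{repair}
For every $\lambda\in(0,1)$ there is $\delta(\lambda)>0$ with the following property. For every measurable matching $M$ with $\m(M)\ge1-\delta(\lambda)$, there is a measurable admissible $\psi$ with $\m(\psi1_{E\setminus M})\le2\lambda$.
\end{lemma}

\begin{proof}
Fix a relation $s_1\cdots s_\ell=1$ with $s_i\in S$ and $\ell$ odd. By \eqref{iso} there is $K$ such that finite sets with $|\partial A|<2d/\lambda$ have $|A|\le K$. Fix an integer $R\ge2d^2(K+\ell)/\lambda^2$. Let $U$ be the set of vertices missed by $M$, and put
\begin{gather*}
\rho(v)=\min\Big(1,\max\Big(\lambda,\,2-\frac{\dist(v,U)}R\Big)\Big),\qquad\rho(uv)=\frac{\rho(u)+\rho(v)}2,\\
\psi_0(e)=(1-\rho(e))1_M(e)+\rho(e)/d.
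\end{gather*}
The error $\xi(v)=1-\sum_{e\ni v}\psi_0(e)$ vanishes on $U$. Since $\rho$ is $1/R$-Lipschitz, $|\xi|\le1/R$ everywhere. Also $\xi(v)=0$ if $\dist(v,U)>2R+1$.

From every vertex $v$ follow the closed walk $s_1\cdots s_\ell$, and add $(-1)^{i-1}\xi(v)/2$ to its $i$th edge. As $\ell$ is odd, this adds $\xi(v)$ to the sum at $v$ and nothing to the other sums. Call the result $\psi$. An edge is used by at most $2\ell$ pairs $(v,i)$, so $|\psi-\psi_0|\le\ell/R$. Thus $\psi$ is a fractional perfect matching with $\psi\ge\lambda/(2d)$.

Let $A$ be a finite set of odd size. We show that $\psi(\partial A)\ge1$. Passing to an odd component, we may assume that $A$ is connected. The cases $|A|=1$ and $|\partial A|\ge2d/\lambda$ are clear, so let $3\le|A|\le K$ and $|\partial A|<2d/\lambda$. Choose $v\in A$, in $U$ if possible. On every edge of $\partial A$, the value of $\psi$ differs from that of $(1-\rho(v))1_M+\rho(v)/d$ by at most $(K+\ell)/R$. By the choice of $R$,
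\[\psi(\partial A)\ge(1-\rho(v))\,|M\cap\partial A|+\rho(v)\frac{|\partial A|}d-\frac\lambda d.\]
Either $v\in U$ and $\rho(v)=1$, or $M$ covers $A$ and $|M\cap\partial A|\ge1$. In both cases Lemma~\ref{mader} gives $\psi(\partial A)\ge1+(\rho(v)-\lambda)/d\ge1$.

At vertices farther than $2R+\ell+2$ from $U$ we have $\psi=(1-\lambda)1_M+\lambda/d$. The other vertices have measure at most $\lambda$ if $\mu(U)$ is small enough. Then $\m(\psi1_{E\setminus M})\le2\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonbip}]
Let $\lambda_n=2^{-n}$ and $\delta_n=\min(\delta(\lambda_n),2^{-n})$. We construct measurable matchings $M_n$ with $\m(M_n)\ge1-\delta_n$. The constant function $1/d$ is admissible by Lemma~\ref{mader}, so Lemma~\ref{edmonds} with $w=1$ gives $M_1$.

Given $M_n$, take $\psi$ from Lemma~\ref{repair} with $\lambda=\lambda_n$. Let $W\ge3/\delta_{n+1}$ be an integer and put $w=W-1_{E\setminus M_n}$. Then $\m(w\psi)\ge W-2\lambda_n$. By Lemma~\ref{edmonds} there is a measurable matching $M_{n+1}$ with
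\[W\,\m(M_{n+1})-\m(M_{n+1}\setminus M_n)\ge W-3\lambda_n.\]
Since $\m(M_{n+1})\le1$, this implies $\m(M_{n+1}\setminus M_n)\le3\lambda_n$ and $\m(M_{n+1})\ge1-\delta_{n+1}$. It follows that $\m(M_n\triangle M_{n+1})\le6\lambda_n+\delta_{n+1}$. These bounds are summable, so $M_n$ converges a.e. The limit is a matching $M$ with $\m(M)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{free}]
If the Cayley graph is bipartite, there is a homomorphism $\chi:\F_k\to\{\pm1\}$ with $\chi(S)=\{-1\}$. Take a free basis $a_1,\dots,a_k$ with $\chi(a_1)=-1$. Replacing $a_i$ by $a_ia_1$ where necessary, we may assume that $\chi(a_i)=1$ for $i>1$. Now $\F_k$ is the HNN extension of $\langle a_2,\dots,a_k\rangle$ over the trivial group, with stable letter $a_1$, and Theorem~\ref{hnn} applies. Part (2) is a case of Theorem~\ref{nonbip}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{oneend}]
Take a generic action of $\langle a\rangle*\langle b\rangle=\Z/3\Z*\Z/3\Z$ on $X$, and let $T$ be the associated $3$-regular treeing. Its edge set is $X$. Its black vertices are the $a$-orbits and its white vertices are the $b$-orbits. By Corollary~\ref{trees}, an integrable flow with net outflow $1$ at black vertices and $-1$ at white vertices must equal $1/3$ on every edge. We measure distances between edges in the line graph of $T$.

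Let $g_1,g_2,\dots$ list the non-empty reduced words of even length in $a^{\pm1},b^{\pm1}$, each infinitely often. Choose a measurable set $A_n\subseteq X$ that meets every $g_n$-orbit in a sequence with gaps between $2^n$ and $2^{n+1}$. Then $\mu(A_n)\le2^{-n}$. For $x\in A_n$, let $x^+$ be the next point of $A_n$ on its orbit. The distance from $x$ to $x^+$ is bounded by some $L_n$.

Choose $R_n$ such that $2^{-R_n}(4R_n+2L_n+2)\le2^{-n}$. Let $Z_n\subseteq X$ be a measurable maximal set with pairwise distances greater than $2R_n$. Then $\mu(Z_n)\le2^{-R_n}$. Measurably assign each $x\in A_n$ to a point of $Z_n$ within distance $2R_n$. For $z\in Z_n$, let $K_{n,z}$ consist of the edges $x$ and $x^+$ for all $x$ assigned to $z$.

For each non-empty $K=K_{n,z}$ add a new edge, the {\it hub} of $K$, with a new black end and a new white end. For every $x\in K$, join the white end of the hub to the black end of $x$, and the black end of the hub to the white end of $x$. Parallel edges are allowed for now. The resulting graph $G$ is measurably bipartite. Its vertex set and its edge set have finite measure, so after normalization it is a locally finite graphing. We check three properties.

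{\it $G$ has a positive fractional perfect matching.} Start with $1/3$ on $T$. For $K=K_{n,z}$ put $\epsilon=2^{-n}/(10|K|)$. Subtract $\epsilon$ from every edge of $K$, give weight $\epsilon$ to the $2|K|$ joining edges, and give weight $1-|K|\epsilon$ to the hub. For each $n$ an edge of $T$ lies in at most two sets $K_{n,z}$, so it loses at most $1/5$ in total.

{\it $G$ has no measurable perfect matching.} Suppose that $M$ is one. If the hub of $K_{n,z}$ is not in $M$, then its ends are matched to a black vertex $u$ and a white vertex $v$ of $T$. Send a unit flow from $u$ to $v$ along $T$. The path has length at most $4R_n+2L_n+2$, so the sum of all these flows is integrable. Add a unit flow from black to white along every edge of $M\cap T$. The result is an integrable, integer-valued flow on $T$ with net outflow $1$ at black vertices and $-1$ at white vertices. This is impossible.

{\it $G$ is one-ended.} Let $F$ be a finite set of vertices in a component of $G$. Enlarging it, we may assume that it meets the corresponding component of $T$ in a subtree. Let $T_1$ and $T_2$ be two of the branches left after deleting this subtree. Choose edges $x$ in $T_1$ and $y$ in $T_2$ at even distance. Then $y=gx$ for a reduced word $g$ of even length. The edges $g^jx$ lie in order on a geodesic line, in $T_1$ for $j\le0$ and in $T_2$ for $j\ge1$. Hence, whenever $g_n=g$, some $K_{n,z}$ meets both branches. This gives infinitely many hubs joining $T_1$ to $T_2$, and only finitely many of them meet $F$. So all the branches lie in one component of $G-F$. Any vertex outside this component is adjacent to $F$, so there are only finitely many of them.

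It remains to reduce the degrees. Replace each vertex of degree $m$ by a path on $2m-1$ vertices, and attach one of the old edges to each odd-numbered vertex of the path. The new graph is simple, measurably bipartite and one-ended, and it has finite measure and maximum degree three. A perfect matching uses exactly one old edge at each path, so it induces a perfect matching of $G$. Finally, let the old edges at a path have weights $p_1,\dots,p_m$. Give the $(2i-1)$st edge of the path weight $p_{i+1}+\dots+p_m$, and the $2i$th edge weight $p_1+\dots+p_i$. This extends the positive fractional perfect matching.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
For $n\ge0$ let $A_n$ be a measurable maximal set of vertices with pairwise distances greater than $2n$. Then $A_0$ is the whole vertex set and $\mu(A_n)\le2^{-n}$. Choose measurable maps $\theta_n:A_n\to A_{n+1}$ that move points by at most $2n+2$. Define integer-valued functions $q_n$, supported on $A_n$, by
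\[q_0=1,\qquad q_{n+1}(u)=\sum_{\theta_n(v)=u}(-1)^{\dist(u,v)}q_n(v).\]
Then $\|q_n\|_1\le1$. For each $v\in A_n$, put the weights $q_n(v),-q_n(v),\dots$ alternately on the path from $v$ to $\theta_n(v)$. Let $\psi_n$ be the sum over all $v$. Its vertex sums are $q_n-q_{n+1}$. For $0<p<1$, subadditivity and H\"older's inequality give
\[\int|\psi_n|^p\le(2n+2)\int_{A_n}|q_n|^p\le(2n+2)\,2^{-n(1-p)}.\]
The supports of the $\psi_n$ and of the $q_n$ have summable measures. So $\psi=\sum_n\psi_n$ is a.e.\ a finite sum, it lies in $L^p$, and its vertex sums are $1$. In the measurably bipartite case, $\psi-1/d$, oriented from one class to the other, is the required circulation.
\end{proof}

\section{Further directions}\label{s:further}

{\bf Regular one-ended graphings.} The fractional perfect matching in Theorem~\ref{oneend} is not bounded away from zero. Our proof relies on the fact that a hub carries at most one unit of flow, however many edges it serves. We could not make the example regular.

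\begin{question}
Does every regular, one-ended, bipartite graphing have a measurable perfect matching?
\end{question}

Together with Theorem~\ref{nonbip}, a positive answer would show that all one-ended groups have the property in Question~\ref{q:kun}. We do not know the answer even for bipartite Schreier graphings of closed hyperbolic surface groups.

{\bf Groups with infinitely many ends.} By Lemma~\ref{flux}, a generic action can have a measurable perfect matching only if some invariant fractional perfect matching has integer flux across every finite cut. This condition is sufficient when $G$ is a tree. It would be interesting to find the exact criterion for all bipartite Cayley graphs of virtually free groups.

\end{document}
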